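# The T1 theorem under Hörmander's condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the David–Journé T1 theorem holds for every kernel satisfying Hörmander's integral condition in both variables. No pointwise bound and no modulus of continuity is needed. We also prove a version for arbitrary, possibly non-doubling, measures on geometrically doubling metric spaces. As an application we characterize the bounded Marcinkiewicz integrals in the setting of Lin and Yang, and answer a question they left open. The main new tool is a self-improvement property of Hörmander's condition.

## 1. Introduction

Let $(X,d)$ be a metric space with a Borel measure $\mu$. Let $K$ be a complex Borel function defined off the diagonal of $X\times X$. *Hörmander's condition* is
$$
\int_{d(x,y)>2d(y,y')}\big(|K(x,y)-K(x,y')|+|K(y,x)-K(y',x)|\big)\,d\mu(x)\le A\qquad(y,y'\in X).\tag{H}
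$$
On $\mathbb R^n$, an $L^2$-bounded operator with such a kernel is of weak type $(1,1)$ and bounded on $L^p$ for $1<p<\infty$ [Ho]. Lin and Yang [LY] proved results of this kind for Marcinkiewicz integrals on non-homogeneous spaces. Such theorems assume one bound and deduce the others. They do not say when the first bound holds.

For Hölder continuous kernels, that question is answered by the T1 theorem of David and Journé [DJ]. Whether (H) suffices in their theorem is a long-standing problem. It is recorded as an unsolved conjecture in [Z], and the minimal regularity is asked for again in [LO, §4].

### Previous results

- Meyer [Me] proved the T1 theorem under a logarithmically strengthened integral condition; see also Han and Hofmann [HH].
- For kernels with a pointwise modulus of continuity $\omega$, the condition $\int_0^1\omega(t)(1+\log\frac1t)^{1/2}\frac{dt}t<\infty$ suffices. This is due to Figiel [F] and Deng, Yan and Yang [DYY].
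- Very recently K. Li [Li] removed the logarithm. He proved the theorem on $\mathbb R^n$ under the pointwise size bound and the pointwise Dini condition $\int_0^1\omega(t)\frac{dt}t<\infty$.
- For non-doubling measures satisfying a growth condition, the theorem is known for Hölder kernels [NTV, HM]. On $\mathbb R^n$ it is also known under the $\log^{1/2}$-Dini condition above [GH].
- In the negative direction, Yang, Yan and Deng [YYD] showed that (H) does not suffice for the analogous theorems on $\dot B^{0,1}_1$ and $\dot F^{0,2}_1$.

### New results

Fix an integer $k_0\ge 0$. A *bump* for a ball $B\subset\mathbb R^n$ of radius $r$ is a function $\varphi\in C_c^\infty(B)$ with $\|\partial^\alpha\varphi\|_\infty\le r^{-|\alpha|}$ for $|\alpha|\le k_0$. An operator $T$ is *weakly bounded* if $|\langle T\varphi,\psi\rangle|\le C_{\rm WB}\,r^n$ whenever $\varphi,\psi$ are bumps for the same ball. We write $T^t$ for the transpose. Under (H), $T1$ and $T^t1$ are defined modulo constants in the usual way.

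**Theorem A.** *Let $T:C_c^\infty(\mathbb R^n)\to\mathcal D'(\mathbb R^n)$ be linear and continuous. Suppose that off the diagonal its kernel is a locally integrable function satisfying* (H). *Then $T$ is bounded on $L^2$ if and only if it is weakly bounded and $T1,T^t1\in\mathrm{BMO}$. Moreover,*
$$\|T\|_{2\to2}\le C_{n,k_0}\big(A+C_{\rm WB}+\|T1\|_{\rm BMO}+\|T^t1\|_{\rm BMO}\big).$$

A metric space is *geometrically doubling* if every ball is covered by a bounded number of balls of half the radius. Put
$$T_{\varepsilon,R}f(x)=\int_{\varepsilon<d(x,y)\le R}K(x,y)f(y)\,d\mu(y).$$

**Theorem B.** *Let $X$ be geometrically doubling, let $\mu$ be any Borel measure that is finite on balls, and let $\kappa\ge1$. Assume* (H) *and*
$$\int_{r<d(x,y)\le2r}\big(|K(x,y)|+|K(y,x)|\big)\,d\mu(y)\le A\qquad(x\in X,\ r>0).\tag{S}$$
*Assume also that, for every ball $B$ of radius $r$ and every $0<\varepsilon<r$,*
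$$\int_B\big(|T_{\varepsilon,r}1|^2+|T^t_{\varepsilon,r}1|^2\big)\,d\mu\le A^2\mu(\kappa B).\tag{T}$$
*Then $\sup_{\varepsilon,R}\|T_{\varepsilon,R}\|_{L^2(\mu)\to L^2(\mu)}\le CA$, where $C$ depends only on $\kappa$ and the geometric doubling constant.*

Condition (T) is necessary with $\kappa=2$, since $T_{\varepsilon,r}1=T_{\varepsilon,r}1_{2B}$ on $B$. Its form is borrowed from [St, Ch. VII]. For convolution kernels, Theorem B is the classical theorem of Benedek, Calderón and Panzone [BCP].

Now take the setting of [LY]. The space $X$ is geometrically doubling, and there is a positive function $\lambda(x,r)$, nondecreasing in $r$, with
$$\mu(B(x,r))\le\lambda(x,r)\le C\lambda(x,r/2),\qquad \lambda(x,r)\le C\lambda(y,r)\ \text{ if } d(x,y)\le r.$$
The kernel $k$ vanishes on the diagonal and satisfies $|k(x,y)|\le C\,d(x,y)/\lambda(x,d(x,y))$. It also satisfies (H) with $d\mu(x)$ replaced by $d\mu(x)/d(x,y)$. The Marcinkiewicz integral is
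$$\mathcal Mf=\Big(\int_0^\infty|\theta_tf|^2\,\frac{dt}t\Big)^{1/2},\qquad \theta_tf(x)=\frac1t\int_{d(x,y)<t}k(x,y)f(y)\,d\mu(y).$$
The spaces $H^1(\mu)$ and $\mathrm{RBMO}(\mu)$ are as in [LY], and $L_b^\infty(\mu)$ consists of the bounded functions with bounded support.

**Theorem C.** *The following are equivalent.*

1. *$\mathcal M$ is bounded on $L^2(\mu)$.*
2. *For some $C$ and $\kappa\ge1$, $\int_B(\mathcal M1_B)^2\,d\mu\le C\mu(\kappa B)$ for all balls $B$.*
3. *$\mathcal M$ is bounded from $L^\infty_b(\mu)$ to $\mathrm{RBMO}(\mu)$.*
4. *$\mathcal M$ is bounded from $H^1(\mu)$ to $L^1(\mu)$.*

Lin and Yang proved (1)⇔(4)⇒(3) and left (3)⇒(4) open [LY, Remark 1.4(iii)]. Testing criteria for non-homogeneous square functions with Hölder kernels are in [MM].

### Method

Condition (H) bounds a sum over scales and gives no decay at any individual scale. So the usual almost orthogonality arguments do not apply. We show instead that a pointwise bound for such a sum improves itself to a conditional $L^2$ bound on blocks of scales, valid on average (§2). We apply this with time measured by the quadratic variation of the test functions (§§3–4).

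The passage to operators (§§5–6) uses random cubes and goodness, ideas from [NTV, HM, GH]. It also uses the telescoping of [BCR] and a splitting of each scale into four terms, as in [Li].

## 2. Self-improvement of Hörmander's condition

Let $(\mathcal F_t)_{t\ge0}$ be a filtration in integer time, with conditional expectations $\mathbb E_t$. Let $\zeta$ be an integrable stopping time. Let $\Psi^j$, $j\ge0$, be bounded random vectors in a finite-dimensional normed space. For $t\ge j$ put
$$\Psi^j_t=\mathbb E_t\Psi^j,\qquad \ell_{j,t}=\|\Psi^j-\Psi^j_t\|.$$
In this section and the next we assume the following martingale form of (H):
$$\sum_{j\le t}\ell_{j,t}\le 1_{\{t<\zeta\}}\quad\text{almost surely, for every }t.\tag{2.1}$$
We will often use that, for any $\mathcal F_s$-measurable $\eta$,
$$\|\Psi-\mathbb E_s\Psi\|\le\|\Psi-\eta\|+\mathbb E_s\|\Psi-\eta\|.\tag{2.2}$$

In §§2–3 the letters $M,N,R$ range over $1,2,4,\dots$, and intervals are sets of integers. Implicit constants in §§2–4 are absolute. Let $\mathcal Y(s,M)$ be the set of $\mathcal F_{s+M}$-measurable variables $Y\ge0$ with $\mathbb E_sY^2\le1$.

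**Proposition 1.** *If $Y_{s,N}\in\mathcal Y(s,4N)$ for all $s$ and $N$, then*
$$\sum_{j}\sum_N\ \sum_{j+N\le s<j+2N}\mathbb E\,[Y_{s,N}\,\ell_{j,s}]\lesssim\mathbb E\zeta .$$

**Proof.** *Reduction.* For fixed $s$, the terms with $j\le s/2$ involve at most two values of $N$. By (2.1) they contribute at most $2\,\mathbb P(s<\zeta)$, and these bounds sum to $2\,\mathbb E\zeta$.

Group the other terms according to $R\le j<2R$. They have $N\le R$ and vanish outside the event $\{\zeta>R\}\in\mathcal F_R$. Since $\sum_RR\,\mathbb P(\zeta>R)\le2\,\mathbb E\zeta$, it suffices to bound each group by $CR$ after conditioning on this event. The conditioning does not change $\mathbb E_t$ for $t\ge R$. So we may let time run over $\mathbb Z$, put $\mathcal F_t=\mathcal F_R$ for $t<R$, and assume $\Psi^j=0$ unless $R\le j<2R$.

For an interval $J$ and $s\ge\max J$, define
$$o_s(J)=\sum_{j\in J}\ell_{j,s},\qquad h(J)=\max_{t\in J}\sum_{j\in J,\ j\le t}\ell_{j,t},\qquad h^s(J)=\max_{t\in J}\sum_{j\in J,\ j\le t}\|\Psi^j_s-\Psi^j_t\|.$$
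Then $0\le h(J)\le1$, and $h(J)$ increases with $J$. The variable $h^s(J)$ is $\mathcal F_s$-measurable, and
$$|h(J)-h^s(J)|\le o_s(J).\tag{2.3}$$
Put
$$\alpha(M)=\sum_s\mathbb E\,h((s,s+M]),\qquad\beta(M)=\sum_s\mathbb E\,o_s((s-2M,s-M]).$$
The function $\alpha$ is nondecreasing, and
$$\alpha(M)\le R+M,\qquad\sum_{M\le8R}\beta(M)\le17R.\tag{2.4}$$
The second bound follows from (2.1): for each $s$ the intervals $(s-2M,s-M]$ are disjoint, and only $R\le s<18R$ contribute.

Write $h_{s,M}=h((s-M,s+M])$ and $\tilde h_{s,M}=h_{s,M}-\mathbb E_sh_{s,M}$.

*Step 1: an $L^1$ bound.* Let $\gamma(M)=\sum_s\mathbb E|\tilde h_{s,M}|$ and $J=(s-2M,s-M]$. Both $h(J)$ and $h_{s,M}$ are at most $h_{s,2M}$. Hence, by (2.3),
$$|h_{s,M}-h^s(J)|\le 2h_{s,2M}-h_{s,M}-h(J)+o_s(J).$$
By (2.2), $\gamma(M)\le2\,[2\alpha(4M)-\alpha(2M)-\alpha(M)+\beta(M)]$. Telescoping and (2.4) give
$$\sum_{M\le8R}\gamma(M)\lesssim R.\tag{2.5}$$

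*Step 2: a one-sided $L^2$ bound.* Let
$$q_{s,M}=\sup_{Y\in\mathcal Y(s,M)}\mathbb E[Y\tilde h_{s,M}]\in[0,1],\qquad q(M)=\sum_sq_{s,M}\le R+2M.$$
Take $Y\in\mathcal Y(s,M)$ and $Y'\in\mathcal Y(s+M,M)$. Put $U=Y-\mathbb E_sY$ and $U'=Y'-\mathbb E_{s+M}Y'$. Since $U\ge-1$ and $h_{s,M}\le h_{s,2M}$,
$$\mathbb E[Y\tilde h_{s,M}]=\mathbb E[Uh_{s,M}]\le\mathbb E[Uh_{s,2M}]+\mathbb E[h_{s,2M}-h_{s,M}].$$
The same holds for $Y'$, $U'$ and $h_{s+M,M}$, because $h_{s+M,M}\le h_{s,2M}$.

The sum $Z=U+U'$ satisfies $Z\ge-2$ and $\mathbb E_sZ=0$. By orthogonality, $\mathbb E_sZ^2\le2$. Thus $Z^+/\sqrt2\in\mathcal Y(s,2M)$, and
$$\mathbb E[Zh_{s,2M}]=\mathbb E[Z\tilde h_{s,2M}]\le\sqrt2\,q_{s,2M}+2\,\mathbb E|\tilde h_{s,2M}|.$$
Take suprema over $Y,Y'$ and sum over $s$:
$$2q(M)\le\sqrt2\,q(2M)+2\gamma(2M)+2\,[\alpha(4M)-\alpha(2M)].$$
Now sum over $M\le4R$. Since $\sqrt2<2$, the terms $q(2M)$ can be absorbed on the left, except for $q(8R)\le17R$. Using (2.4) and (2.5), we obtain
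$$\sum_{M\le4R}q(M)\lesssim R.\tag{2.6}$$

*Step 3: comparison of $o_s$ with $h$.* Fix $s$ and $N=2^m\le R$, and write $h=h_{s,4N}$ and $\tilde h=\tilde h_{s,4N}$. For $0\le i\le m$ put
$$J_i=(s-2^{1-i}N,\ s-2^{-i}N],\qquad x_i=o_s(J_i),\qquad \Sigma_{i+1}=x_0+\dots+x_i.$$
We must bound the sum of $\mathbb E[Y_{s,N}x_0]$ over $s$ and $N$.

Fix $1\le i\le m$. Choose an $\mathcal F_s$-measurable $\vartheta\in J_i$ at which the maximum in $h^s(J_i)$ is attained. Let
$$a=\sum_{j\in J_0\cup\dots\cup J_{i-1}}\ell_{j,\vartheta},\qquad a'=\sum_{j\in J_i,\ j\le\vartheta}\ell_{j,\vartheta}.$$
By the definition of $h$, we have $a+a'\le h$. The triangle inequality gives $a'\ge h^s(J_i)-x_i$, and Jensen's inequality gives $\mathbb E_sa'\ge h^s(J_i)$. Applying (2.2) with $\eta=\Psi^j_\vartheta$, we get
$$\Sigma_i\le a+\mathbb E_sa\le h+\mathbb E_sh-2h^s(J_i)+x_i.$$
By (2.3), $h^s(J_i)\ge\mathbb E_s[h(J_i)-x_i]$. Therefore
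$$\Sigma_i\le\tilde h+V_i+x_i,\qquad\text{where } V_i=2\,\mathbb E_s[h-h(J_i)+x_i]\ge0.$$
Equivalently, $\Sigma_i\le\frac12(\tilde h+V_i+\Sigma_{i+1})$. Iterating from $\Sigma_1=x_0$ gives
$$x_0\le(1-N^{-1})\,\tilde h+\sum_{i=1}^m2^{-i}V_i+N^{-1}\Sigma_{m+1}.$$
This also holds, trivially, when $m=0$.

Multiply by $Y_{s,N}$, take expectations, and sum over $s$ and $N\le R$. The first term contributes $O(R)$ by (2.6). So does the last, because $\Sigma_{m+1}\le1$ and it vanishes unless $R\le s<4R$.

For the middle term, $V_i$ is $\mathcal F_s$-measurable, so
$$\sum_s\mathbb E[Y_{s,N}V_i]\le2\,[\alpha(8N)-\alpha(2^{-i}N)+\beta(2^{-i}N)].$$
By telescoping and (2.4), the sum of this over $2^i\le N\le R$ is $O(iR)$. Since $\sum_i i2^{-i}<\infty$, the proof is complete. ∎

## 3. An estimate at exit times

Let $F_t=(F^1_t,F^2_t)$ be an $\mathbb R^2$-valued martingale with $|F_{t+1}-F_t|\le1$. As in rough path theory, put
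$$\Gamma_{s,t}=\sum_{s\le u<t}(F^1_u-F^1_s)(F^2_{u+1}-F^2_u),\qquad D(s,t)=\max\big(|F_t-F_s|,\ |\Gamma_{s,t}|^{1/2}\big).$$
For $s\le t\le u$ we have Chen's identity
$$\Gamma_{s,u}=\Gamma_{s,t}+\Gamma_{t,u}+(F^1_t-F^1_s)(F^2_u-F^2_t).\tag{3.1}$$
It implies $D(s,u)\le D(s,t)+D(t,u)$.

Let $\tau_{j,0}=j$, and for $k\ge1$ let $\tau_{j,k}=\inf\{t\ge j:D(j,t)\ge2^k\}$. Since $D(t,t+1)\le1$,
$$D(j,t)\le2^{k+1}\qquad(j\le t\le\tau_{j,k}).\tag{3.2}$$
We set $\ell_{j,\infty}=0$.

**Proposition 2.** *Under* (2.1), $\displaystyle\sum_{j\ge0}\sum_{k\ge0}4^k\,\mathbb E\,\ell_{j,\tau_{j,k}}\lesssim\mathbb E\zeta$.

**Proof.** The terms with $k=0$ sum to at most $\mathbb E\zeta$.

Apply the Burkholder–Davis–Gundy inequality conditionally, first to $F$ and then to $\Gamma_{s,\cdot}$. This gives $\mathbb E_s\max_{s\le t\le s+4N}D(s,t)^8\lesssim N^4$. So for a small absolute constant $c>0$,
$$Y_{s,N}=c\Big(1+N^{-2}\max_{s\le t\le s+4N}D(s,t)^4\Big)\in\mathcal Y(s,4N).$$
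For each $j$ and $N$, let $s_N=s_N(j)\in[j+N,j+2N)$ minimize $\mathbb E[Y_{s,N}\ell_{j,s}]$. Proposition 1 gives
$$\sum_j\sum_N\mathbb E[NY_{s_N,N}\,\ell_{j,s_N}]\lesssim\mathbb E\zeta.\tag{3.3}$$

Fix $j$. Note that $s_1=j+1$ and $s_N<s_{2N}<s_N+3N$. For $t\ge s_N$ define the $\mathcal F_t$-measurable variable
$$W_N(t)=N+N^{-1}\max_{s_N\le u\le\min(t,s_{2N})}D(s_N,u)^4\ \le\ c^{-1}NY_{s_N,N}.$$
For $t>j$ let $W(t)=\max\{W_N(t):s_N\le t\}$. Every $N$ occurring here is at most $W(t)$. By the triangle inequality for $D$,
$$D(j,t)\le1+\sum_{N:\,s_N\le t}(NW(t))^{1/4}\lesssim W(t)^{1/2}.$$

Let $k\ge1$ and $\tau=\tau_{j,k}$. On $\{\tau<\infty\}$ there is therefore an $N$ with $s_N\le\tau$ and $W_N(\tau)\ge c'4^k$, where $c'>0$ is absolute. The least such $N$ is $\mathcal F_\tau$-measurable. Apply (2.2) at time $\tau$ with $\eta=\Psi^j_{s_N}$:
$$\mathbb E\,\ell_{j,\tau}\le2\sum_N\mathbb E\big[1_{\{NY_{s_N,N}\ge cc'4^k\}}\,\ell_{j,s_N}\big].$$
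Multiply by $4^k$, sum the geometric series in $k$, and use (3.3). ∎

## 4. The estimate on a tree

Let $\mathcal D_0,\dots,\mathcal D_L$ be successively finer countable partitions of a measure space into sets of finite measure, called cubes. Assume that each cube has finitely many children. Cubes of different generations are regarded as distinct, and null cubes are ignored.

Write $f_Q$ for the average of $f$ on $Q$. Put
$$f_n=\sum_{Q\in\mathcal D_n}f_Q1_Q,\qquad \Delta_nf=f_{n+1}-f_n,\qquad \Delta_Qf=1_Q\Delta_nf\quad(Q\in\mathcal D_n).$$
A *Hörmander family* is a sequence $(\Phi_j)_{0\le j\le L}$ of Banach space valued functions, constant on the cubes of $\mathcal D_L$, such that
$$\sum_{j\le n}\|\Phi_j(y)-\Phi_j(y')\|\le1\quad\text{whenever $y,y'$ lie in the same cube of }\mathcal D_n.$$

**Proposition 3.** *Let $(\Phi_j)$ be a Hörmander family. Let $f,g$ be finite real linear combinations of indicators of cubes of $\mathcal D_L$.*

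(a) *There are finite decompositions $f-f_j=\sum_{k\in\mathbb Z}u_{j,k}$ into functions of the same kind, such that $|u_{j,k}|\le8\cdot2^k$ and*
$$\sum_{j,k}2^k\sum_{Q\in\mathcal D_j}\Big\|\int_Qu_{j,k}\Phi_j\,d\mu\Big\|\lesssim\|f\|_2^2.$$

(b) *If the $\Phi_j$ are scalar, then*
$$\sum_j\Big|\int\Phi_j\sum_{n=j}^{L-1}(f_n-f_j)\,\Delta_ng\,d\mu\Big|\lesssim\|f\|_2^2+\|g\|_2^2.$$

**Proof.** We may work on one cube of $\mathcal D_0$ and normalize its measure to $1$. Put $F=(f,g)$, with $g=0$ for part (a), and assume $F\ne0$.

Realize the passage from each cube to its children by successive splittings into two sets. Let $\nu$ be the total number of splittings. Both assertions are invariant under multiplying $F$ by a power of $2$, with a shift of the index $k$. So we may assume $\|F\|_2^2\ge\nu$.

*A slow walk down the tree.* Suppose the walk is at a set $Q$ that splits into $Q'$ and $Q''$. Put
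$$p=\mu(Q')/\mu(Q),\qquad \epsilon=1/\max(1,|F_{Q'}-F_{Q''}|).$$
At each time step, toss a fair coin and replace $p$ by $p\pm\min(\epsilon,p,1-p)$. When $p$ reaches $1$ or $0$, move to $Q'$ or $Q''$ respectively.

Since $p$ is a martingale, the walk moves to $Q'$ with probability equal to the initial value $p_0$. The expected number of steps of size $\epsilon$ is at most $p_0(1-p_0)/\epsilon^2$. Each shorter step ends the stage with probability at least $\frac12$. So the expected duration of the stage is at most
$$3+p_0(1-p_0)|F_{Q'}-F_{Q''}|^2.$$

Let $\mathcal F_t$ be generated by the first $t$ tosses. Let $\sigma_j$ be the time at which the walk reaches $\mathcal D_j$, let $\zeta=\sigma_L$, and let $\xi\in\mathcal D_L$ be the final cube. Then $\xi$ has law $\mu$. By orthogonality of martingale differences,
$$\mathbb E\zeta\le3\nu+\|F\|_2^2\le4\|F\|_2^2.$$
In this proof, $F_t=\mathbb E_tF(\xi)$ denotes the martingale of the walk. During the stage at $Q$ it equals $pF_{Q'}+(1-p)F_{Q''}$, so its increments have norm at most $1$. Also $F_{\sigma_j}=(f_j(\xi),g_j(\xi))$.

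Define $\Psi^i=(1_{\{\sigma_j=i\}}\Phi_j(\xi))_{0\le j\le L}$, normed by the sum of the norms of its coordinates. These vectors lie in a finite-dimensional space, and
$$\sum_{i\le t}\ell_{i,t}=\sum_{j:\,\sigma_j\le t}\|\Phi_j(\xi)-\mathbb E_t\Phi_j(\xi)\|.$$
If $n$ is the largest index with $\sigma_n\le t$, then the conditional law of $\xi$ is carried by one cube of $\mathcal D_n$. If $t\ge\zeta$, then $\xi$ is already determined. Hence (2.1) holds.

Write $\tau(j,k)=\tau_{\sigma_j,k}$. Proposition 2 gives
$$\sum_{j}\sum_{k\ge0}4^ke_{j,k}\lesssim\|F\|_2^2,\qquad e_{j,k}:=\mathbb E\big\|\Phi_j(\xi)-\mathbb E_{\tau(j,k)}\Phi_j(\xi)\big\|.\tag{4.1}$$

*Proof of (a).* For $k\ge0$ let $U_{j,k}=F^1_{\tau(j,k+1)}-F^1_{\tau(j,k)}$, and define $u_{j,k}(\xi)=\mathbb E[U_{j,k}\mid\xi]$. Since $g=0$, the quantity $D$ is bounded, so only finitely many of these are nonzero. They sum to $f-f_j$, and $|U_{j,k}|\le8\cdot2^k$ by (3.2).

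We have $\mathbb E_{\tau(j,k)}U_{j,k}=0$, and $\{\xi\subset Q\}\in\mathcal F_{\sigma_j}$ for $Q\in\mathcal D_j$. Therefore
$$\int_Qu_{j,k}\Phi_j\,d\mu=\mathbb E\Big[1_{\{\xi\subset Q\}}U_{j,k}\big(\Phi_j(\xi)-\mathbb E_{\tau(j,k)}\Phi_j(\xi)\big)\Big].$$
The norms of these vectors sum over $Q$ to at most $8\cdot2^ke_{j,k}$. Now use (4.1).

*Proof of (b).* By (3.1),
$$\sum_{n=j}^{L-1}\big((f_n-f_j)\Delta_ng\big)(\xi)=\Gamma_{\sigma_j,\zeta}-\sum_{n=j}^{L-1}\Gamma_{\sigma_n,\sigma_{n+1}}.$$
The process $t\mapsto\Gamma_{\sigma_j,t}$, $t\ge\sigma_j$, is an $L^2$-bounded martingale that is constant after $\zeta$. By (3.2), its increment between $\tau(j,k)$ and $\tau(j,k+1)$ is at most $20\cdot4^k$ in absolute value. Arguing as in (a),
$$\sum_j|\mathbb E[\Phi_j(\xi)\Gamma_{\sigma_j,\zeta}]|\le20\sum_{j,k}4^ke_{j,k}\lesssim\|F\|_2^2.$$

For the remaining terms, use $\mathbb E_{\sigma_n}\Gamma_{\sigma_n,\sigma_{n+1}}=0$ and $\sum_{j\le n}|\Phi_j(\xi)-\mathbb E_{\sigma_n}\Phi_j(\xi)|\le1$. These give
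$$\sum_n\sum_{j\le n}|\mathbb E[\Phi_j(\xi)\Gamma_{\sigma_n,\sigma_{n+1}}]|\le\sum_n\mathbb E|\Gamma_{\sigma_n,\sigma_{n+1}}|\lesssim\sum_n\|\Delta_nf\|_2\|\Delta_ng\|_2\le\|F\|_2^2.$$
The middle step uses the inequalities of Davis, Cauchy–Schwarz and Doob. ∎

## 5. Random cubes

Let $X,\mu,\kappa$ be as in Theorem B, and put $\Lambda=16\kappa$. From now on, constants may depend on $\kappa$ and the geometric doubling constant.

Let the integer $m_0$ bound the cardinality of any $r$-separated set in a ball of radius $3r$. Fix $0<\delta\le1/100$ with $4m_0(\Lambda+3)\delta<1$. Given $r_0>0$ and $L$, put $r_n=r_0\delta^n$. For $0\le n\le L$, choose and enumerate a maximal $r_n$-separated set $Z_n\subset X$.

Let $\rho_0,\dots,\rho_L$ be independent, with $\rho_n$ uniform on $\{(1+\frac i{2m_0})r_n:1\le i\le2m_0\}$. Let $\pi_n(x)$ be the first $z\in Z_n$ with $d(x,z)<\rho_n$. The cubes of $\mathcal D_n$ are the nonempty fibres of $\pi_n\circ\dots\circ\pi_L$.

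These partitions are as in §4, and $\mathcal D_n$ depends only on $\rho_n,\dots,\rho_L$. The fibre $Q$ over $z_Q\in Z_n$ lies in $B(z_Q,3r_n)$. Write $\widehat Q$ for the parent of $Q$, and $Q_n(x)$ for the cube of $\mathcal D_n$ containing $x$.

For $n<L$, let $G_n(x)$ be the event that $|d(x,z)-\rho_n|>(\Lambda+3)r_{n+1}$ for all $z\in Z_n$. At most $m_0$ points $z$ can violate this, and each excludes at most one value of $\rho_n$. So $\mathbb P(G_n(x))\ge\frac12$. On $G_n(x)$, the map $\pi_n$ is constant on $B(x,(\Lambda+3)r_{n+1})$, and hence $B(x,\Lambda r_{n+1})\subset Q_n(x)$.

Since $G_n(x)$ depends only on $\rho_n$, we obtain two facts. First,
$$\mathbb P\big(B(x,\Lambda r_m)\not\subset Q_n(x)\big)\le2^{n-m}\qquad(n\le m\le L).\tag{5.1}$$
Second, if $n\ge1$ and $W\ge0$ depends only on $\rho_n,\dots,\rho_L$, then
$$\mathbb EW\le2\,\mathbb E\big[W\,1_{\{B(x,\Lambda r_n)\subset Q_{n-1}(x)\}}\big].\tag{5.2}$$

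Below, $\mathcal D'_n$, $f'_n$, $\Delta'_n$ and $\mathbb E'$ refer to an independent copy of this construction.

**Lemma 4.** *For real $f\in L^2(\mu)$, $\ \sum_{n=0}^L\mathbb{EE}'\|f_n-f'_n\|_2^2\lesssim\|f\|_2^2$.*

**Proof.** Put $\Delta_{-1}f=f_0$, $\Delta_Lf=f-f_L$ and $a_l^2=\mathbb E\|\Delta_lf\|_2^2$. Then $\sum a_l^2=\|f\|_2^2$. We have
$$\|f_n-f_n'\|_2^2=\langle f'_n,f-f_n\rangle+\langle f_n,f-f'_n\rangle.$$
So the sum in the lemma equals $2\sum_{m<l}(l-m)\,\mathbb{EE}'\langle\Delta'_mf,\Delta_lf\rangle$.

A cube of $\mathcal D_l$ contributes nothing to this pairing if it lies in a single cube of $\mathcal D'_{m+1}$. By (5.1), this fails with $\mathbb P'$-probability at most $2^{m+1-l}$. Cauchy–Schwarz bounds the expected pairing by $2^{(m+1-l)/2}a_ma_l$, and the lemma follows. ∎

**Lemma 5.** *Let $P$ be a Borel set. For $m\ge n$, let $\mathcal W_m$ be an $r_m$-separated set. Suppose each $w\in \mathcal W_m$ satisfies $B(w,\Lambda r_m)\subset P$ and, if $m>n$, $B(w,2\Lambda r_{m-1})\not\subset P$. Then*
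$$\sum_{m\ge n}\sum_{w\in \mathcal W_m}\mu(B(w,4\kappa r_m))\lesssim\mu(P).$$

**Proof.** The balls lie in $P$ and have bounded overlap for each $m$. If $m>n$, their points satisfy $\frac12\Lambda r_m\le\operatorname{dist}(x,X\setminus P)\le3\Lambda r_{m-1}$. So each point is covered for only boundedly many $m$. ∎

We also use the dyadic Carleson embedding theorem, which holds for every measure. It says that if $c_Q\ge0$, and for every cube $P$ the sum of $c_Q$ over $P$ and its descendants is at most $\mu(P)$, then $\sum_Qc_Q|f_Q|^2\le4\|f\|_2^2$.

## 6. Proof of Theorem B

We may assume that $K$ is real and $A=1$. Given $\varepsilon<R$, choose $r_0$ so that $r_2=R$, and choose $J\ge2$ with $r_{J+1}\le\varepsilon<r_J$. Let $L>J$.

### 6.1. Single scales

Let $\chi(t)=\min(1,(2-t)^+)$. For $2\le j\le J$ put
$$\psi_j(x,y)=\chi(d(x,y)/r_j)-\chi(d(x,y)/r_{j+1}),\qquad K_j=\psi_jK.$$
Put $K_j=0$ for all other $j$. Let $T_j$ have kernel $K_j$, and set
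$$S_n=\sum_{j>n}T_j,\qquad T=S_1.$$
By (S) and Schur's test, $\|T-T_{\varepsilon,R}\|_{2\to2}\lesssim1$. So it suffices to bound $T$.

The next three estimates hold for the kernels and for their transposes:
$$\sup_x\int|K_j(x,y)|\,d\mu(y)\lesssim1,\tag{6.1}$$
$$\sum_{j\le n}\int|K_j(x,y)-K_j(x,y')|\,d\mu(x)\lesssim1\quad\text{if }d(y,y')<6r_n,\tag{6.2}$$
$$\int_{B(z,4r_n)}|S_n1|^2\,d\mu\lesssim\mu(B(z,4\kappa r_n))\qquad(n\ge1).\tag{6.3}$$

Estimate (6.1) follows from (S). For (6.3), we have $S_n=0$ if $n\ge J$. Otherwise $|S_n1-T_{\varepsilon,4r_n}1|\lesssim1$ by (S), and (T) applies.

In (6.2), the terms $j=n-1,n$ are handled by (6.1). For $j\le n-2$, bound the integrand by
$$|K(x,y)-K(x,y')|\,\psi_j(x,y')+|K(x,y)|\,|\psi_j(x,y)-\psi_j(x,y')|.$$
The first terms are supported where $d(x,y)>2d(y,y')$, and $\sum_j\psi_j\le1$. So (H) bounds their total integral. The second term has integral $O(r_n/r_j)$ by (S). This proves (6.2).

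By (6.2) and its transpose, each of the two sequences
$$\Phi_j(y)=\frac{T_j1_{Q_L(y)}}{\mu(Q_L(y))}\in L^1(\mu),\qquad\qquad \Phi_j=(T_j1)_L\tag{6.4}$$
is a bounded multiple of a Hörmander family. The same holds with $T^t_j$ in place of $T_j$, and in either system of cubes. For the first family, $\int u\,\Phi_j\,d\mu=T_ju$ whenever $u$ is constant on the cubes of $\mathcal D_L$.

**Lemma 6.** *Let $1\le n<L$, and let $u$ be a random function that is constant on the cubes of $\mathcal D'_{n+1}$. Then $\|S_n\mathbb E'u\|_2^2\lesssim\mathbb E'\|u\|_2^2$.*

**Proof.** Put $\bar u=\mathbb E'u$ and $U=(\mathbb E'|u|^2)^{1/2}$. We have
$$S_n\bar u(x)=\bar u(x)\,S_n1(x)+\sum_{j>n}\int K_j(x,y)\big(\bar u(y)-\bar u(x)\big)\,d\mu(y).$$
If $K_j(x,y)\ne0$, then (5.1) and Cauchy–Schwarz give
$$|\bar u(y)-\bar u(x)|\le2^{(n+1-j)/2}\big(U(x)+U(y)\big).$$
By (6.1) and Schur's test, the sum over $j$ has $L^2$ norm $\lesssim\|U\|_2$.

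Let $m(x)$ be the least $m\in[n+1,L)$ with $B(x,\Lambda r_m)\subset Q'_{n+1}(x)$, or $L$ if there is none. By (6.1), $|S_n1(x)-S_{m(x)}1(x)|\lesssim m(x)-n$. By (5.1), $\mathbb E'(m(x)-n)^2\lesssim1$. Hence
$$|\bar u(x)S_n1(x)|^2\lesssim U(x)^2+\mathbb E'\,|u(x)S_{m(x)}1(x)|^2.$$

It remains to show that $\int_P|S_{m(x)}1(x)|^2\,d\mu(x)\lesssim\mu(P)$ for each $P\in\mathcal D'_{n+1}$. Recall that $S_L=0$. For $m<L$, take a maximal $r_m$-separated subset $\mathcal W_m$ of $\{x\in P:m(x)=m\}$. Apply (6.3) to the balls $B(w,4r_m)$, $w\in \mathcal W_m$, and sum using Lemma 5. ∎

### 6.2. The decomposition

Let $f,g$ be real Lipschitz functions with bounded support and $\|f\|_2=\|g\|_2=1$. Multiples of such functions are dense in real $L^2(\mu)$. As $L\to\infty$, we have $f'_L\to f$ and $g_L\to g$ in $L^2$, uniformly in the random parameters. The operator $T$ is bounded, being a finite sum of bounded operators. So it suffices to prove
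$$|\mathbb{EE}'\langle Tf'_L,g_L\rangle|\lesssim1.$$

In the term $T_j$, split $f'_L=f'_j+(f'_L-f'_j)$ and $g_L=g_j+(g_L-g_j)$. Then telescope $f'_j\otimes g_j$ from generation $1$. This gives $\langle Tf'_L,g_L\rangle=\mathrm I+\mathrm{II}+\mathrm{III}+\mathrm{IV}$, where $n$ runs over $1\le n<L$ and
$$
\begin{aligned}
\mathrm I&=\sum_j\langle T_j(f'_L-f'_j),\,g_L-g_j\rangle,\\
\mathrm{II}&=\langle S_1f'_1,g_1\rangle+\sum_n\langle S_n\Delta'_nf,\Delta_ng\rangle,\\
\mathrm{III}&=\sum_j\langle T_jf'_j,\,g_L-g_j\rangle+\sum_n\langle S_nf'_n,\Delta_ng\rangle,\\
\mathrm{IV}&=\sum_j\langle T^t_jg_j,\,f'_L-f'_j\rangle+\sum_n\langle S^t_ng_n,\Delta'_nf\rangle.
\end{aligned}
$$
Lemma 6 and Cauchy–Schwarz give $|\mathbb{EE}'\,\mathrm{II}|\lesssim1$. Terms III and IV are symmetric. So only I and III remain.

### 6.3. Term I

Apply Proposition 3(a) to the first family in (6.4) and to its transpose. We obtain decompositions $f'_L-f'_j=\sum_ku_{j,k}$ and $g_L-g_j=\sum_kv_{j,k}$, with $|u_{j,k}|,|v_{j,k}|\lesssim2^k$ and
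$$\sum_{j,k}2^k\|T_ju_{j,k}\|_1\lesssim1,\qquad\sum_{j,k}2^k\sum_{Q\in\mathcal D_j}\|T^t_j(1_Qv_{j,k})\|_1\lesssim1.\tag{6.5}$$
Bound $|\langle T_ju_{j,k},v_{j,l}\rangle|$ by $C2^l\|T_ju_{j,k}\|_1$ when $l\le k$, and by $C2^k\|T_j^tv_{j,l}\|_1$ when $k<l$. Summing over the smaller index and using (6.5) gives $|\mathrm I|\lesssim1$.

### 6.4. Term III

*Step 1: replacing $T_jf'_j$ by $f_jT_j1$.* The error in the first sum of III is
$$\sum_{j,k}\sum_{Q\in\mathcal D_j}\int\big(f'_j(y)-f_Q\big)\,T^t_j(1_Qv_{j,k})(y)\,d\mu(y).$$
The part where $|f'_j(y)-f_Q|\le2^k$ is $O(1)$ by (6.5). In the remaining part, use $|v_{j,k}|\lesssim2^k$ and sum over $k$. This gives at most a constant times
$$\sum_j\iint|K_j(x,y)|\,|f'_j(y)-f_j(x)|^2\,d\mu(x)\,d\mu(y).\tag{6.6}$$
If $K_j(x,y)\neq0$ and $B(x,\Lambda r_j)\subset Q_{j-1}(x)$, then $f_{j-1}(x)=f_{j-1}(y)$. So (5.2) gives, whenever $K_j(x,y)\ne0$,
$$\mathbb E|f_j(y)-f_j(x)|^2\le4\,\mathbb E\big(|\Delta_{j-1}f(x)|^2+|\Delta_{j-1}f(y)|^2\big).$$
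Together with (6.1) and Lemma 4, this shows that (6.6) has expectation $O(1)$.

*Step 2: replacing $f_j$ by $f_n$.* Put $w_n=\sum_{j\le n}T_j1$. Proposition 3(b), applied to the second family in (6.4), gives
$$\sum_j\langle f_jT_j1,\,g_L-g_j\rangle=\sum_n\langle f_nw_n,\Delta_ng\rangle+O(1).$$
With $p_n=\mathbb E'f'_n$, we have shown that
$$\mathbb{EE}'\,\mathrm{III}=\mathbb E\sum_n\sum_{Q\in\mathcal D_n}t_Q+O(1),\qquad t_Q=\langle f_Qw_n+S_np_n,\ \Delta_Qg\rangle.$$

*Step 3: good cubes.* Call $Q\in\mathcal D_n$ *good* if $B(z_Q,\Lambda r_n)\subset\widehat Q$. For a fixed centre $z\in Z_n$, the fibre $Q$ over $z$ and the number $t_Q$ depend only on $\rho_n,\dots,\rho_L$. By (5.2),
$$\mathbb E\sum_Q|t_Q|\le2\,\mathbb E\sum_{Q\ \rm good}|t_Q|.$$
Let $b=T1=w_n+S_n1$. Then
$$f_Qw_n+S_np_n=(f_Q-f_{\widehat Q})\,w_n+S_n(p_n-f_{\widehat Q})+f_{\widehat Q}\,b.$$
We estimate the three contributions in turn.

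(i) By the transpose of (6.2), $w_n$ has oscillation $O(1)$ on $Q$. Since $\Delta_Qg$ has mean zero, the first contribution is at most
$$C\sum_Q|f_Q-f_{\widehat Q}|\,\mu(Q)^{1/2}\|\Delta_Qg\|_2\lesssim1.$$

(ii) On $Q$, the function $S_nu$ depends only on the values of $u$ in $B(z_Q,4r_n)$. Apply Lemma 6 to $f'_n-f_{\widehat Q}$, restricted to the cubes of $\mathcal D'_n$ that meet this ball. This gives
$$\int_Q|S_n(p_n-f_{\widehat Q})|^2\,d\mu\lesssim\mathbb E'\int_{B(z_Q,10r_n)}|f'_n-f_{\widehat Q}|^2\,d\mu.$$
For good $Q$, we have $f_{\widehat Q}=f_{n-1}$ on $B(z_Q,10r_n)$. These balls have bounded overlap for each $n$. By Cauchy–Schwarz and Lemma 4, the expected second contribution is at most
$$C\Big(\sum_n\mathbb{EE}'\|f'_n-f_{n-1}\|_2^2\Big)^{1/2}\lesssim1.$$

(iii) The third contribution is at most $\big(\sum_{Q\ \rm good}|f_{\widehat Q}|^2\|\Delta_Qb\|_2^2\big)^{1/2}$. By Carleson embedding, it suffices to show that for every cube $P$,
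$$\sum_{Q\text{ a good strict descendant of }P}\|\Delta_Qb\|_2^2\lesssim\mu(P).\tag{6.7}$$
Consider the strict descendants $Q$ of $P$ with $B(z_Q,\Lambda r_m)\subset P$, where $m$ is the generation of $Q$. These include all the good ones. Let $\mathcal Q$ be the family of those that are maximal in the tree order. By orthogonality, the left side of (6.7) is at most $\sum_{Q\in\mathcal Q}\int_Q|b-b_Q|^2\,d\mu$.

For $Q\in\mathcal D_m$, the bounded oscillation of $w_m$ and (6.3) give
$$\int_Q|b-b_Q|^2\,d\mu\lesssim\mu(B(z_Q,4\kappa r_m)).$$
By maximality and the bound $d(z_Q,z_{\widehat Q})<2r_{m-1}$, the centres of the cubes in $\mathcal Q$ satisfy the hypotheses of Lemma 5, starting at the generation after that of $P$. This proves (6.7), and with it Theorem B. ∎

## 7. Proof of Theorem A

Necessity is classical. An $L^2$-bounded operator is weakly bounded, and under (H) both it and its transpose map $L^\infty$ to BMO [St, Ch. IV].

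For sufficiency, normalize so that $A+C_{\rm WB}+\|T1\|_{\rm BMO}+\|T^t1\|_{\rm BMO}\le1$. Let $\phi_{x,r}\ge0$ be a standard mollifier of integral $1$ supported in $B(x,r)$. If $v\in C_c^\infty$ vanishes on $B(x,3r)$, then (H) gives
$$\Big|\int K(x,z)v(z)\,dz-\langle Tv,\phi_{x,r}\rangle\Big|\le\|v\|_\infty.\tag{7.1}$$
The integral converges absolutely at almost every point of $B(x,r)$ by local integrability, and hence at $x$ by (H).

*Condition (S).* Fix $y$ and $r$, and let $v=\phi_{y,r/8}$. For $r<|x-y|\le2r$, apply (7.1) with radius $r/8$. Together with weak boundedness, it gives $|\int K(x,z)v(z)\,dz|\lesssim r^{-n}$. By (H),
$$\int_{|x-y|>r}\Big|K(x,y)-\int K(x,z)v(z)\,dz\Big|\,dx\le1.$$
Hence $\int_{r<|x-y|\le2r}|K(x,y)|\,dx\lesssim1$. The same argument applies to $T^t$.

*Condition (T).* Let $B=B(x_0,r)$. Let $\varphi$ be a standard cutoff equal to $1$ on $8B$ and supported in $9B$. For $\psi\in C_c^\infty(2B)$ with mean zero, (H) gives $|\langle T1-T\varphi,\psi\rangle|\le\|\psi\|_1$. So on $2B$, the distribution $T\varphi$ is the sum of $T1$, a constant, and a function bounded by $1$.

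Weak boundedness gives $|\langle T\varphi,\phi_{x_0,r}\rangle|\lesssim1$. The John–Nirenberg inequality therefore yields
$$\int_{2B}|T\varphi|^2\lesssim r^n.$$
Let $x\in B$ and $\varepsilon<r$. Let $\eta$ be a standard cutoff equal to $1$ on $B(x,3\varepsilon)$ and supported in $B(x,4\varepsilon)$. Using in turn (S), (7.1) and weak boundedness,
$$T_{\varepsilon,r}1(x)=\int K(x,z)(\varphi-\eta)(z)\,dz+O(1)=\langle T\varphi,\phi_{x,\varepsilon}\rangle+O(1).$$
Young's inequality gives $\int_B|T_{\varepsilon,r}1|^2\lesssim r^n$. The same holds for $T^t$.

*Conclusion.* By Theorem B, the truncations are uniformly bounded on $L^2$. Let $T_0$ be a weak limit along a sequence with $\varepsilon\to0$ and $R\to\infty$. Then $E=T-T_0$ is weakly bounded, and $\langle Ef,g\rangle=0$ when $f$ and $g$ have disjoint supports.

Fix $f,g\in C_c^\infty$. Take a smooth partition of unity $\eta_i(x)=\eta_0(x/\epsilon-i)$, $i\in\mathbb Z^n$, with $\eta_0$ compactly supported. The function $f\eta_i$ is a bump at scale $\epsilon$ multiplied by $C(|f(\epsilon i)|+O(\epsilon))$, and likewise for $g$. Hence
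$$|\langle Ef,g\rangle|\le\sum_{|i-i'|\le C}|\langle E(f\eta_i),g\eta_{i'}\rangle|\lesssim\epsilon^n\sum_i|f(\epsilon i)g(\epsilon i)|+O_{f,g}(\epsilon).$$
Letting $\epsilon\to0$ gives $|\langle Ef,g\rangle|\lesssim\|f\|_2\|g\|_2$. So $\|T\|_{2\to2}\lesssim1$. ∎

## 8. Proof of Theorem C

The implication (1)⇒(2) is trivial, and (1)⇔(4)⇒(3) is [LY, Theorem 1.1 and Remark 1.4(ii)]. We prove (2)⇒(1) and (3)⇒(2). Constants may now depend on those in the hypotheses.

### (2) implies (1)

The size condition and the properties of $\lambda$ give
$$\int_{B(x,r)}\big(|k(x,y)|+|k(y,x)|\big)\,d\mu(y)\lesssim r.\tag{8.1}$$
Take arbitrary $r_0$ and $J$, and let $L>J$. For $0\le j\le J$ define
$$\Theta_jf(x)=\big(\theta_tf(x)\,1_{(r_{j+2},r_{j+1}]}(t)\big)_{t>0}\in L^2(dt/t).$$
It suffices to prove $\sum_j\|\Theta_jf\|_2^2\lesssim\|f\|_2^2$ for real Lipschitz $f$ with bounded support, uniformly in $r_0$ and $J$.

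The kernel $\mathbf k_j$ of $\Theta_j$ has norm at most $Cr_j^{-1}|k(x,y)|1_{\{d(x,y)<r_j\}}$. By (8.1), the operators $\Theta_j$ are uniformly bounded on $L^1$ and $L^\infty$.

Let $j\le n$ and $d(y,y')<6r_n$. By (8.1), the region $d(x,y)\le12r_n$ contributes $O(r_n/r_j)$ to $\int\|\mathbf k_j(x,y)-\mathbf k_j(x,y')\|\,d\mu(x)$. Outside this region, the integrand is at most
$$Cr_j^{-1}1_{\{d(x,y)<7r_j\}}\Big(|k(x,y)-k(x,y')|+(r_n/r_j)^{1/2}|k(x,y)|\Big).$$
The second term comes from the values of $t$ between $d(x,y)$ and $d(x,y')$. Since $\sum_jr_j^{-1}1_{\{d(x,y)<7r_j\}}\lesssim1/d(x,y)$, the analogue of (6.2) holds for $\mathbf k_j$.

Proposition 3(a), with values in $L^1(\mu;L^2(dt/t))$, now gives $f_L-f_j=\sum_lu_{j,l}$ with $|u_{j,l}|\lesssim2^l$ and $\sum_{j,l}2^l\|\Theta_ju_{j,l}\|_1\lesssim\|f\|_2^2$. Therefore
$$\sum_j\|\Theta_j(f_L-f_j)\|_2^2\le2\sum_{j}\sum_{i\le l}\|\Theta_ju_{j,i}\|_\infty\|\Theta_ju_{j,l}\|_1\lesssim\|f\|_2^2.\tag{8.2}$$

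For $Q\in\mathcal D_j$ let $Q^\circ=\{x:B(x,\Lambda r_{j+1})\subset Q\}$. On $Q^\circ$ we have $\Theta_jf=\Theta_j(f-f_j)+f_Q\Theta_j1$. By (5.2),
$$\sum_j\|\Theta_jf\|_2^2\le4\,\mathbb E\sum_j\|\Theta_j(f-f_j)\|_2^2+4\,\mathbb E\sum_Qc_Q|f_Q|^2,\qquad c_Q=\int_{Q^\circ}\|\Theta_j1\|^2\,d\mu.$$
For large $L$, the first term is $O(\|f\|_2^2)$ by (8.2).

It remains to check the Carleson condition for $c_Q$. Let $P\in\mathcal D_n$. Let $X_m$ be the set of $x$ for which $m$ is the least integer greater than $n$ with $B(x,\Lambda r_m)\subset P$. The sum of $c_Q$ over $P$ and its descendants is at most
$$\sum_{m>n}\int_{X_m}\int_0^{r_m}|\theta_t1(x)|^2\,\frac{dt}t\,d\mu(x).$$
Take a maximal $r_m$-separated set $\mathcal W_m\subset X_m$. For $x\in B(w,r_m)$ and $t\le r_m$, we have $\theta_t1(x)=\theta_t1_{B(w,2r_m)}(x)$. By (2) and Lemma 5, the last sum is at most
$$C\sum_m\sum_{w\in \mathcal W_m}\mu(B(w,2\kappa r_m))\lesssim\mu(P).$$
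Carleson embedding completes the proof of (1).

### (3) implies (2)

We use three published facts.

- A function $F\in\mathrm{RBMO}(\mu)$ comes with constants $F_B$ such that $\int_B|F-F_B|^2\,d\mu\lesssim\|F\|_{\rm RBMO}^2\,\mu(2B)$. This is the John–Nirenberg inequality of [Hy, §6].
- Every ball $B$ has a concentric dilate $\widetilde B\supset B$ with $\mu(6\widetilde B)\lesssim\mu(\widetilde B)$ and $|F_B-F_{\widetilde B}|\lesssim\|F\|_{\rm RBMO}$. This follows from [LY, Lemma 2.1(iii)] and the definition of RBMO.
- Under (3), $\int_B\mathcal Mf\,d\mu\lesssim\mu(2B)\|f\|_\infty$ for every bounded $f$ supported in a ball $B$ [LY, (4.3)].

Let $\mu(B)>0$ and $F=\mathcal M1_B$, so that $\|F\|_{\rm RBMO}\lesssim1$. The third fact, applied to $\widetilde B$, shows that the average of $F$ over $\widetilde B$ is $O(1)$. The first fact then gives $|F_{\widetilde B}|\lesssim1$, and the second gives $|F_B|\lesssim1$. Using the first fact again, $\int_BF^2\,d\mu\lesssim\mu(2B)$. This is (2). ∎
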